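# One-bit oversampling attains the entropy bound, up to side information of vanishing rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** A bandlimited signal of amplitude $\mu$ is to be represented by $\lambda$ signs per Nyquist interval and recovered by a fixed low-pass filter. The best known error is $2^{-0.102\lambda}$, for small $\mu$. The entropy bound of Krahmer and Ward allows $2^{-H_2((1+\mu)/2)\lambda}$. We prove that the entropy bound is attained, at every amplitude and uniformly in time, if the decoder also receives an arbitrarily small linear correction carrying arbitrarily few bits per sample. With no correction we raise the exponent from $0.102$ to $0.296$. Both results hold in $D$ variables with $\lambda^D$ in place of $\lambda$. The main tool is an entropy theorem for singular inner functions. It also gives the sharp symbol-rate threshold at which binary faster-than-Nyquist signalling reaches Shannon capacity at high signal-to-noise ratio.

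## 1. The problem and the results

Beta encoders and golden ratio encoders [W] were designed to combine the robustness of one-bit Sigma-Delta modulation with the efficiency of binary expansions. Their bits have unequal weights $\beta^{-n}$, which the decoder must learn to exponential precision. Behind that work lies the question of whether unequal weights are needed. How efficient can equally weighted bits be?

For $\kappa>1$, a *$\kappa$-kernel* is a real Schwartz function $\varphi$ whose Fourier transform equals $1$ on $[-\pi,\pi]$ and vanishes outside $[-\kappa\pi,\kappa\pi]$. For a bounded array $x$ on $\mathbb Z^D$ put
$$L_\lambda x(t)=\lambda^{-D}\sum_{n\in\mathbb Z^D}x_n\prod_{i=1}^D\varphi(t_i-n_i/\lambda).$$
Let $\mathcal B_\mu$ be the set of continuous $f:\mathbb R^D\to[-\mu,\mu]$ with spectrum in $[-\pi,\pi]^D$. If $\lambda>\kappa$ and $x_n=f(n/\lambda)$, then $L_\lambda x=f$. The problem is to make $\|L_\lambda q-f\|_\infty$ small with $q_n\in\{\pm1\}$. As usual, exponents are quoted in the limit $\kappa\downarrow1$.

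### Previous results

For $D=1$, Daubechies and DeVore [DD] obtained superpolynomial accuracy. Güntürk [G1] obtained $2^{-r\lambda}$ with $r\approx0.076$. Deift, Güntürk and Krahmer [DGK] reached $r=\pi/(6e^2\log2)\approx0.102$ for $\mu<0.058$. To my knowledge this is still the record; see the recent account in [JKL].

Counting gives $r\le1$ [CD, G1]. Krahmer and Ward [KW] improved this to
$$r\le H_2\big((1+\mu)/2\big),$$
where $H_2$ is the binary entropy function. Whether the counting bound is tight is recorded as an open problem in [DGK]; see also [C+].

For $D\ge2$, the setting of digital halftoning, polynomial bounds are proved in [KrV, KL]. I know of nothing better than the bound $2^{-c\lambda}$ obtained by quantizing each row separately, although there are $\lambda^D$ bits per Nyquist cell.

### New results

Let $\mathcal A=-\mathcal A\subset[-1,1]$ be a finite alphabet containing $\pm1$. Let $R(\mu)$ be the largest entropy, in bits, of an $\mathcal A$-valued random variable with mean at least $\mu$. For one bit, $R(\mu)=H_2((1+\mu)/2)$.

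An *$\varepsilon$-correction* is a real $B\times m$ matrix $U$ with $m\le\varepsilon B$ and absolute row sums at most $\varepsilon$. Cut every line of $\mathbb Z^D$ parallel to the first axis into the blocks $[jB,(j+1)B)$. A *$U$-array* is an array $y$ that on each block equals $Us$ for some $s\in\{0,1\}^m$. Thus $|y_n|\le\varepsilon$, and $y$ depends linearly on at most $\varepsilon$ auxiliary bits per sample.

**Theorem A (the sharp exponent).** Fix $D\ge1$, $0<\mu<1$ and a $\kappa$-kernel.

1. Suppose $r\kappa^D<R(\mu)$ and $\varepsilon>0$. There is an $\varepsilon$-correction $U$, independent of $\lambda$, with the following property. For all large $\lambda$ and every $f\in\mathcal B_\mu$, there are $q\in\mathcal A^{\mathbb Z^D}$ and a $U$-array $y$ such that
$$\|L_\lambda(q+y)-f\|_\infty\le2^{-r\lambda^D}.$$
2. If $r>R(\mu)$, no such $U$ exists once $\varepsilon$ is small enough.

**Theorem B (no correction).** Let $\sigma$ be a positive integer with $\mu<2-\cosh(\pi/\sqrt\sigma)$, and let $r\kappa^D<\pi^2/(8\sigma\log2)$. For all large $\lambda$ and every $f\in\mathcal B_\mu$ there is $q\in\{\pm1\}^{\mathbb Z^D}$ with
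$$\|L_\lambda q-f\|_\infty\le2^{-r\lambda^D}.$$
For $D=1$ the bits come from a greedy Sigma-Delta modulator.

Taking $\sigma=6$ gives the exponent $0.2966\ldots$ on the amplitude range of [DGK].

The third result concerns sinc pulses sent $\lambda$ times faster than the Nyquist rate through white Gaussian noise. Let $P_n$ be the $n\times n$ Toeplitz matrix whose symbol is the indicator of $[-\pi/\lambda,\pi/\lambda]$. Let $X\in\mathcal A^n$ have i.i.d. entries of entropy $H$ nats, and let $Z$ be an independent standard Gaussian vector. The information rate per symbol is
$$\mathcal I(\lambda,\mathrm{snr})=\lim_{n\to\infty}\tfrac1n\,I\big(X;\sqrt{\mathrm{snr}}\,P_n^{1/2}X+Z\big).$$
The limit exists by subadditivity.

**Theorem C (capacity threshold).** If $\lambda\to\infty$ and $\frac1{2\lambda}\log(1+\mathrm{snr})\to a>0$, then $\mathcal I(\lambda,\mathrm{snr})\to\min(H,a)$.

So fair signs asymptotically achieve Shannon capacity as soon as the symbol rate exceeds the capacity in bits. Earlier work treats symbol rates tending to infinity at fixed signal-to-noise ratio [YC], or gives single-letter lower bounds [SOW].

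**What is not proved.** I do not remove the correction from Theorem A. With $y=0$, the optimal small-amplitude exponent remains undetermined in $[0.2966,1]$. The proof of Theorem A gives no useful bound on the block length $B$.

**Sources of ideas.** Section 2 adapts Hochman's strategy for self-similar measures [H] to an infinite-dimensional system, and uses the Kaimanovich–Vershik inequality [KaV]. A rigidity argument for prediction covariances replaces Hochman's inverse theorem. Lemma 2.2 begins with an argument of Borwein, Erdélyi and Kós [BEK]. The squaring step in Section 4 goes back to Rogers [R]. The filters of Section 3 follow the noise-shaping principle of Gerzon and Craven [GC]. The series $P$ in Section 5.2 is Güntürk's [G1, G2].

**Conventions.** Logarithms and entropies below are natural. We identify sequences with power series, so products are convolutions. A power series also acts as a lower triangular Toeplitz matrix. We write $[u]_n$ for the first $n$ coefficients of $u$, and $\|u\|_1$ for the $\ell^1$ norm of its coefficients. Inequalities $\preceq$ between infinite symmetric matrices refer to all finite upper-left blocks.

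## 2. An entropy theorem for singular inner functions

For $a\ge0$ let
$$S_a(z)=\exp\Big(-a\,\frac{1+z}{1-z}\Big),\qquad G_a=1/S_a .$$
Then $S_a(0)=e^{-a}$, and $|S_a|=1$ almost everywhere on the unit circle.

Let $X=(X_n)_{n\ge0}$ be i.i.d. with values in a finite subset of $\mathbb R$ and entropy $H$. Let $Z$ be an independent sequence of independent standard Gaussians. For a random vector $V\in\mathbb R^n$, let $\mathcal H(V)$ be its differential entropy minus $\frac n2\log(2\pi e)$. If $A$ is independent of $Z$, then
$$\mathcal H(A+[Z]_n)=I(A;A+[Z]_n)\ge0 .$$

Put $F_a(n)=\mathcal H([G_aX+Z]_n)\le nH$. Split the output at time $n$, apply the chain rule, and condition also on the first $n$ inputs. This gives
$$F_a(n+m)\ge F_a(n)+F_a(m). \tag{1}$$
The same holds with any real power series in place of $G_a$. Hence
$$J(a):=\lim_nF_a(n)/n=\sup_nF_a(n)/n$$
exists and is lower semicontinuous in $a$.

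**Theorem 2.1.** $J(a)\ge\min(H,a)$.

We first show that a block of inputs can be decoded if one waits a constant multiple of its length.

**Lemma 2.2.** For each $a>0$ there is an integer $K$ such that the following holds for all large $T$. If $p\ne0$ is a polynomial of degree less than $T$ whose coefficients are differences of letters, then $\|[G_ap]_{KT}\|_\infty\ge e^{\sqrt T}$.

*Proof.* Constants $c,C$ depend only on $a$ and the alphabet. Let $\delta=T^{-1/2}$. Write $p=z^jp_0$ with $|p_0(0)|\ge c$. In the unit disc, $|p_0(z)|\le C/(1-|z|)$.

The function $\log(C/(1-|z|))$ is integrable on the circle $|z-\frac14|=\frac34$. The arc of this circle within distance $\delta$ of $1$ has harmonic measure at least $c\delta$ as seen from $0$. By subharmonicity, $|p_0|\ge e^{-C/\delta}$ somewhere on that arc. On the arc we also have $|z^j|\ge e^{-2\sqrt T}$. Thus $\tilde p(w)=p(1-\delta w)$ satisfies
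$$\max_{|w|\le1}|\tilde p|\ge e^{-C\sqrt T},\qquad \max_{|w|\le5}|\tilde p|\le e^{C\sqrt T}.$$

Let $0<\theta\le\frac12$. Apply the three circles theorem with centre $2\theta$ and radii $\theta,2,4$. It gives $w$ with $|w-2\theta|=\theta$ and
$$\log|\tilde p(w)|\ge-C\sqrt T\log(2/\theta).$$
Put $z=1-\delta w$. Since $\operatorname{Re}(1/w)\ge1/(3\theta)$,
$$\log|G_a(z)p(z)|\ge\frac{2a\sqrt T}{3\theta}-a-C\sqrt T\log\frac2\theta\ \ge\ 2\sqrt T$$
once $\theta$ is fixed small enough. Also $|z|\le e^{-\theta\delta/2}$ for large $T$.

Cauchy's estimate on $|z|=1-n^{-1/2}$ gives $|(G_ap)_n|\le e^{C\sqrt n}$ for $n\ge2$. For large $K$, the terms with $n\ge KT$ therefore contribute at most
$$\sum_{n\ge KT}\exp\big(C\sqrt n-\theta n/(2\sqrt T)\big)\le1$$
to $G_a(z)p(z)$. So some earlier coefficient has modulus at least $(e^{2\sqrt T}-1)/(KT)$. ∎

**Lemma 2.3.** If $a>0$ and $J(a)<H$, then $J(a)\ge b+J(a-b)$ for some $b\in(0,a]$.

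The idea is as follows. If $J(a)<H$, an old block of inputs retains uncertainty that shows up in later outputs. Many independent copies of this uncertainty can be added without increasing the entropy rate. Their sum is locally Gaussian, and its covariance is forced to approach that of $G_bZ$.

*Proof.* Write $F,J,G,S$ for $F_a,J(a),G_a,S_a$. Take $K$ from Lemma 2.2 and put $c=(H-J)/K>0$. In Steps 1–4 an integer $k$ is fixed, $T\to\infty$, and $N=KT$.

**Step 1. Prediction errors of an old block.** Let $X^\circ$ consist of i.i.d. letters on $[-T,0)$ and zeros elsewhere, and let $\xi=GX^\circ$. For $n\ge-T$ observe
$$W_n=\xi_n+\tilde Z_n .$$
The $\tilde Z_n$ are independent centred Gaussians, of variance $1$ for $n<0$ and $1/k$ for $n\ge0$. Let $\mathcal F_t$ be generated by the $W_n$ with $n<t$. For $t\ge0$ define
$$\zeta_t=\sqrt k\,\big(\xi_{t+i}-\mathbb E[\xi_{t+i}\mid\mathcal F_t]\big)_{i\ge0},\qquad \Gamma_t=\mathrm{Id}+\mathbb E\,\zeta_t\zeta_t^{\mathsf T}.$$
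Thus $\Gamma_t/k$ is the error covariance of the best prediction of $(W_{t+i})_{i\ge0}$ from $\mathcal F_t$.

Since $(S\xi)_n=0$ for $n\ge0$, we have $\xi1_{\ge t}=-G\,1_{\ge t}\,S(\xi1_{<t})$. Substituting $\xi=W-\tilde Z$ on the right shows that
$$\zeta_t=\eta_t-\mathbb E[\eta_t\mid\mathcal F_t],\qquad \eta_t=\sqrt k\;G\,1_{\ge t}\,S(\tilde Z1_{<t}),$$
where $\eta_t$ is reindexed to start at $0$. The sequence $\eta_t$ is Gaussian.

Let $s_n$ be the coefficients of $S$. Because $|S|=1$ on the circle,
$$\sum_{l\ge1}s_{i+l}s_{j+l}=(\mathrm{Id}-SS^{\mathsf T})_{ij}.$$
Hence $\operatorname{Cov}\eta_t\to GG^{\mathsf T}-\mathrm{Id}$ entrywise as $t\to\infty$, uniformly in $T$. So there is $t_0=t_0(k)$ such that for $t\ge t_0$,
$$\Gamma_t\preceq GG^{\mathsf T}+\tfrac1k\mathrm{Id}\ \text{ on the first $k$ coordinates},\qquad \mathbb E\,\zeta_{t,i}^4\le C_i\quad(i<k). \tag{2}$$
The constants $C_i$ do not depend on $k$, $t$ or $T$. For every $t\ge0$ we also have $(\Gamma_t)_{00}\le1+ke^{2a}$.

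Let $\mathcal R\Gamma$ be the Schur complement of the $(0,0)$ entry of $\Gamma$:
$$\langle(\mathcal R\Gamma)u,u\rangle=\min_{u_0\in\mathbb R}\big\langle\Gamma(u_0,u),(u_0,u)\big\rangle .$$
The map $\mathcal R$ is monotone and concave. The optimal linear update of the time-$t$ predictor using $W_t-\mathbb E[W_t\mid\mathcal F_t]$ has error covariance $\mathcal R\Gamma_t/k$. Conditional expectation does at least as well, so $\Gamma_{t+1}\preceq\mathcal R\Gamma_t$. The averages $\bar\Gamma_t=\frac1k\sum_{j=0}^{k-1}\Gamma_{t+j}$ therefore satisfy
$$\bar\Gamma_{t+1}\preceq\mathcal R\bar\Gamma_t. \tag{3}$$

**Step 2. The prediction error is often substantial.** By Lemma 2.2 and a union bound, $X^\circ$ can be decoded from $\mathcal F_N$ with error probability $o(1)$. Fano's inequality shows that its conditional entropy given $\mathcal F_N$ is $o(T)$. Its conditional entropy given $\mathcal F_0$ is $TH-F(T)$. By the Gaussian bound on mutual information,
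$$(H-J-o(1))T\le\sum_{0\le t<N}I(X^\circ;W_t\mid\mathcal F_t)\le\tfrac12\sum_{0\le t<N}\mathbb E\,\zeta_{t,0}^2 .$$
So $(\bar\Gamma_t)_{00}-1$ has average at least $2c-o(1)$ over $0\le t<N$. By (2), it is at most $e^{2a}$ for $t\ge t_0$. Consequently
$$(\bar\Gamma_t)_{00}\ge1+c\quad\text{for a proportion at least }ce^{-2a}-o(1)\text{ of }t\in[t_0,N). \tag{4}$$

**Step 3. Adding old blocks costs no entropy.** Take independent copies $(\xi^j,W^j)$, $0\le j<k$, of the experiment in Step 1, all independent of $X$. Put
$$Y_n=(GX)_n+\sum_{j<k}W^j_{n+j}\quad(n\ge0),\qquad \mathcal G_t=\bigvee_{j<k}\mathcal F^j_{t+j}.$$
The $k$ noises add up to a standard Gaussian sequence. Hence $[Y]_N=V+\sum_j\Xi^j$, where $\Xi^j=(\xi^j_{j+n})_{0\le n<N}$. Here $V$ has the law of $[GX+Z]_N$ and is independent of $\mathcal G_0$ and the $\Xi^j$.

Run the original channel for $T+j+N$ steps. Split its output at time $T+j$, and condition also on the $j$ inputs that follow the first $T$. Reducing the noise in the $j$ corresponding observations can only lower the conditional entropy. Therefore
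$$F(T+j+N)\ge F(T+j)+\mathcal H(V+\Xi^j\mid\mathcal F^j_j).$$
Since $F(n)=Jn+o(n)$, it follows that
$$I(\Xi^j;V+\Xi^j\mid\mathcal F^j_j)=\mathcal H(V+\Xi^j\mid\mathcal F^j_j)-F(N)=o(N).$$
The $\Xi^j$ are independent given $\mathcal G_0$. The chain rule and data processing now give
$$\mathcal H([Y]_N\mid\mathcal G_0)\le F(N)+\sum_{j<k}I(\Xi^j;V+\Xi^j\mid\mathcal F^j_j)=JN+o(N). \tag{5}$$

**Step 4. Choosing a time.** Define
$$f_m(t)=\mathcal H\Big(\Big[GX+Z+k^{-1/2}\sum_{j<k}\zeta^j_{t+j}\Big]_m\ \Big|\ \mathcal G_t\Big).$$
Then $f_m(t)\ge F(m)$. Also
$$f_m(t)=\mathcal H(Y_{[t,t+m)}\mid\mathcal G_t,X_{<t})\le\sum_{n=t}^{t+m-1}\mathcal H(Y_n\mid Y_{<n},\mathcal G_0).$$
The summands are nonnegative. By (5), the average of $f_m(t)/m$ over $0\le t\le N-m$ is at most $J+o(1)$.

Choose $m_1<m_2<\cdots$, independently of $k$, with $J-F(m_i)/m_i\le4^{-i}$. The nonnegative quantity
$$\sum_{i=1}^k2^i\,\frac{f_{m_i}(t)-F(m_i)}{m_i}$$
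has average at most $1+o(1)$ over $0\le t\le N-m_k$. Put $M=2e^{2a}/c$. By Markov's inequality and (4), for each $k$ there are $T$ and $t\ge t_0(k)$ such that
$$(\bar\Gamma_t)_{00}\ge1+c,\qquad f_{m_i}(t)\le m_i(J+M2^{-i})\quad(i\le k). \tag{6}$$

**Step 5. The Gaussian limit.** Let $k\to\infty$ with these choices. By (2), along a subsequence $\bar\Gamma_t$ converges entrywise to a matrix $\Gamma$. Moreover $\bar\Gamma_{t+1}-\bar\Gamma_t=(\Gamma_{t+k}-\Gamma_t)/k\to0$ entrywise. From (2), (3) and (6),
$$\mathrm{Id}\preceq\Gamma\preceq GG^{\mathsf T},\qquad \Gamma\preceq\mathcal R\Gamma,\qquad \Gamma_{00}\ge1+c. \tag{7}$$

Fix $m$. Given $\mathcal G_t$, the vectors $[\zeta^j_{t+j}]_m$ are independent and centred. Their conditional covariances are independent random matrices with bounded second moments, by (2). The average of these matrices therefore tends in probability to the $m\times m$ block of $\Gamma-\mathrm{Id}$. The sum of the conditional fourth moments, divided by $k^2$, tends to $0$ in mean.

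By Lyapunov's central limit theorem, the conditional law of $k^{-1/2}\sum_j[\zeta^j_{t+j}]_m$ tends weakly, in probability, to the Gaussian law with this covariance.

Let $\Gamma=\Lambda\Lambda^{\mathsf T}$ be the Cholesky factorization. Mutual information is nonnegative and weakly lower semicontinuous. So Fatou's lemma and (6) yield
$$\mathcal H([GX+\Lambda Z]_{m_i})\le m_i(J+M2^{-i})\qquad\text{for every }i. \tag{8}$$

**Step 6. Rigidity.** Let $\Lambda^{(n)}$ be $\Lambda$ with its first $n$ rows and columns deleted. It is the Cholesky factor of $\mathcal R^n\Gamma$. Since $\mathcal R(GG^{\mathsf T})=GG^{\mathsf T}$, (7) shows that $\mathcal R^n\Gamma$ increases and is bounded above by $GG^{\mathsf T}$.

Hence $\Lambda^{(n)}$ converges entrywise. Its limit is unchanged by deleting the first row and column, so it is the Toeplitz matrix of a formal power series $\ell$. We have $\ell(0)>1$ and
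$$\mathrm{Id}\preceq\ell\ell^{\mathsf T}\preceq GG^{\mathsf T}.$$

These inequalities say that all finite Toeplitz matrices of $1/\ell$ and of $S\ell$ are contractions. Both series are therefore analytic and bounded by $1$ in the unit disc. Their product $S$ has no zeros. So $\log|\ell|$ is harmonic, and
$$0\le\log|\ell(z)|\le a\operatorname{Re}\frac{1+z}{1-z}.$$
The Herglotz measure of $\log|\ell|$ is thus dominated by a point mass at $1$. It follows that $\ell=G_b$ for some $0<b\le a$.

Finally fix $p$. Apply the chain rule in windows of length $p$, conditioning on all earlier coordinates of $X$ and $Z$:
$$\mathcal H([GX+\Lambda Z]_m)\ge\sum_{0\le l<\lfloor m/p\rfloor}\mathcal H([GX+\Lambda^{(lp)}Z]_p).$$
The last incomplete window contributes a nonnegative amount, because the diagonal entries of $\Lambda$ are at least $1$. As $l\to\infty$, the summands tend to
$$\mathcal H([G_aX+G_bZ]_p)=bp+F_{a-b}(p).$$
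By (8), $J\ge b+F_{a-b}(p)/p$. Let $p\to\infty$. ∎

*Proof of Theorem 2.1.* Suppose $J(a)<H$. The set of $a'\in[0,a]$ with $J(a')+a-a'\le J(a)$ contains $a$. It is closed, by lower semicontinuity. Let $a_0$ be its least element, so that $J(a_0)<H$. If $a_0>0$, Lemma 2.3 produces a smaller element. Hence $a_0=0$ and $J(a)\ge a$. ∎

## 3. Filters

We use Carlson's inequality for functions on the circle:
$$\|g\|_1\le C\big(\|g\|_{L^2}+\|g\|_{L^2}^{1/2}\|g'\|_{L^2}^{1/2}\big). \tag{9}$$

Take $D=1$ and $0\le t\le1/\lambda$. The sequence $\lambda^{-1}\varphi(t+n/\lambda)$ has a Fourier series supported in $[-\kappa\pi/\lambda,\kappa\pi/\lambda]$. That series is $O(1)$ and has derivative $O(\lambda)$. Applying (9) to its product with $g$ gives, for bounded $v$,
$$\|L_\lambda(gv)\|_\infty\le C\lambda\,\|v\|_\infty\sup_{|\omega|\le\kappa\pi/\lambda}\big(|g|+|g'|\big)(e^{i\omega}). \tag{10}$$

Let $\psi$ be a second kernel with $\hat\psi=1$ on the support of $\hat\varphi$, and write $L^\psi_\lambda$ for its operator. Put $(\Sigma x)_n=L^\psi_\lambda x(n/\lambda)$. For large $\lambda$, Poisson summation gives, in any dimension,
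$$L_\lambda\Sigma x=L_\lambda x. \tag{11}$$

Let $\chi\ge0$ be smooth, even and compactly supported, with integral $2\pi$. Define
$$\Psi_\lambda(z)=\frac1{2\pi}\int\frac{e^{i\omega}+z}{e^{i\omega}-z}\,\lambda\chi(\lambda\omega)\,d\omega=1+\frac1\pi\sum_{n\ge1}\hat\chi(n/\lambda)z^n .$$
For large $\lambda$, $|\omega|\le\pi$ and $|z|\le1$,
$$\operatorname{Re}\Psi_\lambda(e^{i\omega})=\lambda\chi(\lambda\omega),\qquad |\Psi_\lambda'(z)|\le C\min(\lambda^2,|1-z|^{-2}). \tag{12}$$
The first derivative bound comes from the series and the second from the integral. Also $\Psi_\lambda\to(1+z)/(1-z)$, together with its derivative, away from $z=1$.

Given $a>0$, put
$$h=(1-z)^2S_a,\qquad h_\lambda=(1-z)^2e^{-a\Psi_\lambda}.$$
By (12), $h_\lambda$ and $h_\lambda'$ are uniformly bounded. Dominated convergence and (9) give
$$\|h_\lambda-h\|_1\to0. \tag{13}$$

Given $a'<a/\kappa$, choose $\theta$ with $a'/a<\theta<1/\kappa$, and choose $\chi\ge\theta$ on $[-\kappa\pi,\kappa\pi]$. Then (10) and (12) give
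$$\|L_\lambda(h_\lambda v)\|_\infty\le C\lambda e^{-a\theta\lambda}\|v\|_\infty=o(e^{-a'\lambda})\,\|v\|_\infty. \tag{14}$$

## 4. From entropy to a block code for every input

Fix $0<\mu<1$ and $0<a<R(\mu)\log2$. Choose an $\mathcal A$-valued distribution with entropy greater than $a$ and mean greater than some $\mu_1>\mu$. Asymptotic notation in this section refers to $B\to\infty$, and $|\cdot|$ is the Euclidean norm on vectors.

For $\Delta\in\mathbb R^B$ and a power series $g$ with $g(0)\ne0$, let
$$\Phi_g\Delta=g\cdot[\Delta/g]_B-\Delta .$$
This sequence is supported in $[B,\infty)$. It is the feedback that must be sent to later blocks to turn the block error $\Delta$ into a multiple of $g$.

Let $\mathcal P\subset\mathbb R^B$ be the space of polynomial sequences of degree less than $d=\lceil C_0\sqrt B\rceil$. Let $\Pi$ be the orthogonal projection onto $\mathcal P$. The next lemma shows that only $\Pi\Delta$ matters.

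**Lemma 4.1.** If $C_0=C_0(a)$ is large enough, then for large $B$, every $e\perp\mathcal P$ with $\|e\|_\infty\le B$ satisfies $\|\Phi_he\|_1\le\exp(-\sqrt B)$.

*Proof.* Put $\delta=B^{-1/2}$. The polynomial $e(z)$ vanishes to order $d$ at $1$. Schwarz's lemma on the disc $|w-1|\le6\delta$ gives
$$|e(w)|\le2^{-d}\exp(C\sqrt B)\qquad\text{for }|w-1|\le3\delta .$$

The function $e/h$ is holomorphic off $w=1$ and is $O(|w|^{B-3})$ at infinity. Moving the contour in Cauchy's formula for the Taylor remainder gives, for $|z|<1$,
$$\Phi_he(z)=h(z)z^B\operatorname*{Res}_{w=1}\frac{e(w)}{h(w)w^B(w-z)} .$$
If $|z-1|\ge2\delta$, compute the residue on $|w-1|=\delta$. Otherwise use $|w-1|=3\delta$; the pole at $w=z$ then contributes an extra term $-e(z)$ to $\Phi_he(z)$. In both cases $|w-z|\ge\delta$ and $|h(w)w^B|^{-1}\le\exp(C\sqrt B)$. So $|\Phi_he|\le2^{-d}\exp(C\sqrt B)$ on the disc.

The first $B$ coefficients of $1/h$ are at most $\exp(C\sqrt B)$, by Cauchy's estimate, and $h'$ is bounded. Hence $|(\Phi_he)'|\le\exp(C\sqrt B)$. The constants $C$ do not depend on $C_0$. Apply (9). ∎

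Define a set of words and a symmetric convex body in $\mathcal P$:
$$Q=\Big\{q\in\mathcal A^B:\sum q_n\ge\mu_1B\Big\},\qquad E=\big\{\Pi[hv]_B:\ v\in\mathbb R^B,\ \|v\|_\infty\le B^{-8}\big\}.$$
The body $E$ has diameter $O(B^{-7})$. It contains a ball of radius $\exp(-O(\sqrt B))$, by the bound on the coefficients of $1/h$.

**Lemma 4.2.** $\operatorname{vol}_d(\Pi Q+E)\ge e^{-o(B)}$.

*Proof.* Fix $\tau\ge1$ and let $Y=[X+\tau S_aZ]_B$. The $B\times B$ matrix of $S_a$ has determinant $e^{-aB}$ and norm at most $1$. By Theorem 2.1 applied to $X/\tau$, the differential entropy of $Y$ is at least $\frac B2\log(2\pi e\tau^2)-o(B)$.

Also $\operatorname{Cov}Y\preceq(1+\tau^2)\mathrm{Id}$. Subtracting the Gaussian bound for the component orthogonal to $\mathcal P$, we find that $\Pi Y$ has differential entropy at least $-B/(2\tau^2)-o(B)$.

With probability $1-o(1)$ we have $[X]_B\in Q$ and $\|[\tau Z]_B\|_\infty\le B$. On this event $[\tau S_aZ]_B=[hv]_B$ with $\|v\|_\infty\le B^3$, so
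$$\Pi Y\in\Omega:=\Pi Q+B^{11}E .$$
Condition on whether the event occurs. Use the volume bound on the event and the Gaussian bound on its complement. This bounds the differential entropy of $\Pi Y$ above by $(1-o(1))\log\operatorname{vol}\Omega+O(d\log B)$.

Since $\tau$ is arbitrary, $\operatorname{vol}\Omega\ge e^{-o(B)}$. Finally, $B^{11}E$ is covered by $(3B^{11})^d=e^{o(B)}$ translates of $E$. ∎

**Proposition 4.3.** For every $\varepsilon>0$ and all large $B$ there are an $\varepsilon$-correction $U$ with $B$ rows, a vector $c\in\mathbb R^B$ with $\sum c_n\ge\mu B$, and a compact set $\mathcal K\subset\mathbb R^B$ with nonempty interior, such that:

(a) $\|\Phi_h\Delta\|_1\le B^{-6}$ for every $\Delta\in\mathcal K$;

(b) for either choice of sign and every $w$ with $\|w\|_\infty\le B^{-3}$, there are $q\in\mathcal A^B$ and a binary vector $s$ with $q+Us-(\pm c+w)\in\mathcal K$.

*Proof.* Let $\mathcal K=\{\Delta:|\Delta|\le4\sqrt B,\ \Pi\Delta\in2E\}$. Each $\Delta\in\mathcal K$ equals $[hv]_B+e$, with $\|v\|_\infty\le2B^{-8}$ and $e$ as in Lemma 4.1. Therefore
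$$\|\Phi_h\Delta\|_1\le\|h\|_1\|v\|_1+\exp(-\sqrt B)\le B^{-6},$$
which is (a).

Identify $\mathcal P$ with $\mathbb R^d$ by an orthonormal basis $b_1,\dots,b_d$. Put $\rho=B^{-2}$ and $O=[-\rho/2,\rho/2)^d$. The set $\Pi Q+E$ is covered by $e^{o(B)}$ translates of $O$. By Lemma 4.2, one of them, $c+O$, meets it in a set $A$ of volume at least $e^{-o(B)}$.

The centre $c$ lies within $o(1)$ of $\Pi Q$. Since $\mathcal P$ contains the constant sequences, $\sum c_n\ge\mu B$. Also $|c|\le\sqrt B+o(1)$.

Now work in the torus $\mathcal P/\rho\mathbb Z^d$ with normalized measure. If the complement of a set $A'$ has measure $\beta$, then for uniformly random $u$ the complement of $A'\cup(A'+u)$ has mean measure $\beta^2$. Iterating, we find $u_1,\dots,u_{m'}\in O$ such that the complement of
$$A+\{0,u_1\}+\dots+\{0,u_{m'}\}$$
has measure at most $\exp(-2^{m'}e^{-o(B)})$.

The image of $E$ in the torus has measure at least $e^{-O(B)}$. So for some $m'=o(B)$, every translate of $E$ meets the displayed set. Every $t\in c+O$ then satisfies
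$$t\in A+\sum_is_iu_i+\rho n+E$$
for some $s_i\in\{0,1\}$ and $n\in\mathbb Z^d$. Necessarily $\|n\|_\infty\le m'+2\le B$.

Let the columns of $U$ be the vectors $\pm u_i$ and the vectors $\pm2^l\rho b_j$ with $1\le2^l\le B$. There are $o(B)$ of them, and their lengths sum to $O(B^{-1/2})$. So $U$ is an $\varepsilon$-correction for large $B$.

Take $t=c+\Pi w$, which lies in $c+O$, and expand the coordinates of $n$ in binary. We obtain $q\in Q$ and $s$ with $\Pi(q+Us-c-w)\in2E$. The norm bound defining $\mathcal K$ is immediate. This proves (b) for the plus sign. For the minus sign, apply this to $-w$ and negate. ∎

## 5. The encoders

Let $\mathcal C$ be a uniformly bounded set of sequences on $\mathbb Z$, closed under pointwise convergence. Call an array *admissible* if all its lines in the first direction belong to $\mathcal C$. Say that $\mathcal C$ has property $\mathbf P_D(\mu,a)$ if the following holds.

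> For every $\kappa$-kernel, every $a'<a/\kappa^D$ and all large $\lambda$, each array $x$ on $\mathbb Z^D$ with $\|x\|_\infty\le\mu$ has an admissible $p$ with $\|L_\lambda(p-x)\|_\infty\le e^{-a'\lambda^D}$.

Each recursion below starts at a finite index, with all sequences in the recursion set to zero before it. The estimates do not depend on that index. Letting it tend to $-\infty$ along a pointwise convergent subsequence gives the two-sided statement.

### 5.1 The sharp exponent in one variable

Let $a<R(\mu)\log2$, and fix $B,U,c,\mathcal K$ from Proposition 4.3. Let $\mathcal C$ consist of the sequences $q+y$, with $q\in\mathcal A^{\mathbb Z}$ and $y$ a $U$-array. We show that $\mathcal C$ has $\mathbf P_1(\mu,a)$. From now on $B$ is fixed and $\lambda\to\infty$.

*The total feedback is small.* Write $\Phi=\Phi_{h_\lambda}$. By (13), $\|\Phi\Delta\|_1\le2B^{-6}$ on $\mathcal K$ for large $\lambda$. Choose $B$ vectors of $\mathcal K$ whose determinant has maximal modulus. By Cramer's rule, every element of $\mathcal K$ is a combination of them with coefficients in $[-1,1]$. Hence
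$$\sum_n\ \sup_{\Delta\in\mathcal K}|(\Phi\Delta)_n|\le2B^{-5}. \tag{15}$$

*Reduction to a small input.* Let $\|x\|_\infty\le\mu$. Since $\sum c_n\ge\mu B$, a greedy choice of signs gives a sequence $c^*$, equal to $\pm c$ on each block, such that $x-c^*$ has bounded partial sums. The bound depends only on $B$ and $c$.

Put $w^0=\Sigma(x-c^*)$. Summation by parts gives $\|w^0\|_\infty=O(1/\lambda)$. By (11), $L_\lambda(c^*+w^0)=L_\lambda x$.

*The recursion.* Suppose $\Delta_i\in\mathcal K$ has been chosen for the blocks $i<j$. Let $w_j$ be the restriction to block $j$ of
$$w^0+\sum_{i<j}z^{iB}\Phi\Delta_i .$$
By (15), $\|w_j\|_\infty\le B^{-3}$. Proposition 4.3(b) provides $q_j$ and $s_j$ with
$$\Delta_j:=q_j+Us_j-c^*_j-w_j\in\mathcal K,$$
where $c^*_j$ is the $j$th block of $c^*$. Concatenating the blocks gives
$$q+y-c^*-w^0=\sum_jz^{jB}(\Delta_j+\Phi\Delta_j)=h_\lambda v,$$
where $v$ has blocks $[\Delta_j/h_\lambda]_B$. By (13) and compactness of $\mathcal K$, $v$ is bounded independently of $\lambda$ and $x$. Now (14) gives $\mathbf P_1(\mu,a)$.

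### 5.2 A greedy scheme without correction

Let $\gamma=\pi/\sqrt\sigma$ and $a=\pi^2/(8\sigma)$, and suppose $\cosh\gamma<2-\mu$. We show that $\{\pm1\}^{\mathbb Z}$ has $\mathbf P_1(\mu,a)$. Consider
$$P(z)=1-\frac{\sinh\gamma}{\gamma}\sum_{j\in\mathbb Z}\frac{(-1)^j}{1+\sigma j^2}\,z^{1+\sigma j^2}.$$
The classical sums
$$\sum_{j\in\mathbb Z}\frac{(-1)^j}{1+\sigma j^2}=\frac\gamma{\sinh\gamma},\qquad \sum_{j\in\mathbb Z}\frac1{1+\sigma j^2}=\gamma\coth\gamma$$
give $P(1)=0$ and $\|P-1\|_1=\cosh\gamma$.

The derivative $P'$ is a constant multiple of $\sum_j(-1)^jz^{\sigma j^2}$. By Poisson summation,
$$\sum_j(-1)^je^{-\sigma tj^2}=\sqrt{\frac\pi{\sigma t}}\,\sum_je^{-\pi^2(j+1/2)^2/(\sigma t)} .$$
Integrating from $0$ gives $|P(e^{-t})|\le Ce^{-2a/t}$ for $0<t\le1$.

In the variable $(1+z)/(1-z)$, the function $P/S_a$ has exponential type in the right half-plane. It is bounded on the imaginary axis and on the positive real axis. The Phragmén–Lindelöf principle in each quadrant shows that it is bounded.

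Thus $P_1=(1-z)^2P/S_a$ is bounded and analytic in the disc. Its boundary values equal $z^2P\bar h$, which has an absolutely convergent Fourier series. So $P_1\in\ell^1$, and $(1-z)^4P=hP_1$.

For $0<\rho<1$ let $K_\rho=(1-z)/(1-\rho z)$. Then $\|K_\rho\|_1=2$, and $\|(K_\rho-1)(1-z)\|_1\to0$ as $\rho\uparrow1$. Multiples of $1-z$ are dense among the $\ell^1$ series vanishing at $1$. Hence
$$hP_1(1-\rho z)^{-4}=K_\rho^4P\to P\qquad\text{in }\ell^1 .$$

Fix $\rho$ close to $1$. Let $g$ be $h_\lambda P_1(1-\rho z)^{-4}$ divided by its constant term. By (13), $\|g-1\|_1<2-\mu$ for large $\lambda$. Run the greedy scheme
$$u_n=x_n+\sum_{j\ge1}g_jv_{n-j},\qquad q_n=\operatorname{sign}u_n,\qquad v_n=q_n-u_n,$$
with $\operatorname{sign}0=1$. By induction $|u_n|\le2$ and $|v_n|\le1$. So $q-x=gv$ is $h_\lambda$ times a uniformly bounded sequence, and (14) gives $\mathbf P_1(\mu,a)$.

### 5.3 Adding a variable costs nothing in the exponent

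**Lemma 5.1.** If $\mu<\mu'$, then $\mathbf P_D(\mu',a)$ implies $\mathbf P_{D+1}(\mu,a)$.

*Proof.* Let $0<a'<a/\kappa^{D+1}$. Choose $\kappa_1>\kappa$, numbers $a_2<a_1<a/\kappa_1^D$, and $\theta<1/\kappa$, such that $a_2\theta>a'$. Take $\psi$ in (11) to be a $\kappa_1$-kernel, and take $\chi\ge\theta$ on $[-\kappa\pi,\kappa\pi]$. Put
$$A=a_2\lambda^D,\qquad g=\exp\big(A(1-\Psi_\lambda)\big).$$
Then $g(0)=1$. By (9) and (12), $\|g\|_1\le\lambda^{O(1)}e^A$. On the arc $|\omega|\le\kappa\pi/\lambda$,
$$|g|+|g'|\le\lambda^{O(1)}e^{A-A\theta\lambda}.$$

Write $x$ as a sequence of $D$-dimensional layers $x_n$, indexed by the last coordinate. Recursively set
$$u_n=x_n+\sum_{j\ge1}g_jv_{n-j}.$$
Use $\mathbf P_D(\mu',a)$ with the kernel $\psi$ to choose an admissible layer $p_n$ such that $v_n=\Sigma(p_n-u_n)$ satisfies $\|v_n\|_\infty\le e^{-a_1\lambda^D}$. This is legitimate because $\|g\|_1e^{-a_1\lambda^D}\to0$, so that $\|u_n\|_\infty\le\mu'$.

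By (11), the layers $p_n-x_n$ and $\sum_{j\ge0}g_jv_{n-j}$ have the same $D$-dimensional reconstruction. Applying (10) in the last variable gives
$$\|L_\lambda(p-x)\|_\infty\le\lambda^{O(1)}e^{A-A\theta\lambda}\le e^{-a'\lambda^{D+1}}$$
for large $\lambda$. ∎

The hypotheses of Theorems A(1) and B remain true when $\mu$ is slightly increased. Both theorems now follow from Sections 5.1 and 5.2 by applying Lemma 5.1 $D-1$ times and taking $x_n=f(n/\lambda)$. ∎

## 6. The converse: proof of Theorem A(2)

This is the counting argument of [KW], with the correction included. Choose $0<\delta<\mu/4$ such that
$$r(1+\delta)^{-D}>R(\mu-4\delta)+\delta .$$
Suppose that an $\varepsilon$-correction with $\varepsilon\le\delta$ achieves error $\eta=2^{-r\lambda^D}$ for all large $\lambda$.

Take a real Schwartz function $\phi$ with spectrum in $[-\pi,\pi]^D$ that equals $1$ at $0$ and vanishes elsewhere on $(1+\delta)\mathbb Z^D$. For some $c_\delta>0$, all the functions
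$$f=\mu-\delta+\sum_kc_k\,\phi\big(\cdot-(1+\delta)k\big),\qquad |c_k|\le c_\delta,$$
take values in $[\mu-2\delta,\mu]$. Use only the nodes in $[0,T]^D$, and take $c_k\in3\eta\mathbb Z$. This gives at least $(c_\delta/3\eta)^{(T/(1+\delta))^D}$ signals that are pairwise at least $3\eta$ apart on $[0,T]^D$.

Their encodings must differ at sample points in $[-T_0,T+T_0]^D$, where $T_0$ does not depend on $T$. Integrating $L_\lambda(q+y)$ over this cube shows that $q$ has mean at least $\mu-4\delta$ there, once $\lambda$ and then $T$ are large. By the method of types, the number of such encodings is at most
$$2^{(\lambda T)^D(R(\mu-4\delta)+\varepsilon+o(1))}.$$
Compare the two counts, let $T\to\infty$, and then let $\lambda\to\infty$. This contradicts the choice of $\delta$. ∎

## 7. Proof of Theorem C

Clearly $\mathcal I\le H$. The Gaussian bound and Szegő's theorem give $\mathcal I\le\frac1{2\lambda}\log(1+\mathrm{snr})$.

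For the lower bound fix $0<a'<a$ and $\tau\ge1$. In Section 3 choose $\chi$ supported in $[-\pi,\pi]$ with $a'\max\chi<a$, and let $g=e^{a'\Psi_\lambda}$. For large $\lambda$, (12) gives
$$|g(e^{i\omega})|^2\le1+\mathrm{snr}\cdot1_{|\omega|\le\pi/\lambda}.$$
So the $n\times n$ Toeplitz matrix $M$ of $g/\tau$ satisfies $M^{\mathsf T}M\preceq\tau^{-2}\mathrm{Id}+\mathrm{snr}\,P_n$.

The observation $MX+Z$ can therefore be simulated from $X/\tau+Z'$ and $\sqrt{\mathrm{snr}}\,P_n^{1/2}X+Z''$, where the noises are independent. The first of these carries at most $n/(2\tau^2)$ nats about $X$. Using superadditivity (1) for $g$, we obtain for every fixed $m$
$$\mathcal I(\lambda,\mathrm{snr})+\frac1{2\tau^2}\ \ge\ \frac1m\,\mathcal H\big([gX/\tau+Z]_m\big).$$

As $\lambda\to\infty$, $g\to G_{a'}$ coefficientwise. Let $\lambda\to\infty$ and then $m\to\infty$. Theorem 2.1 gives
$$\liminf\mathcal I\ge\min(H,a')-\frac1{2\tau^2}.$$
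Finally let $\tau\to\infty$ and $a'\uparrow a$. ∎
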